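\documentclass[draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\allowdisplaybreaks
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Lo}{L^{\rm out}}
\newcommand{\Li}{L^{\rm in}}
\newcommand{\Hn}{\bar H}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cs}{C_{\rm sum}}

\begin{document}
\title{Multiple Access Channel with Message-Dependent Cribbing:\\
The Capacity Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiple access channel (MAC) with controlled partial cribbing, where one encoder
overhears a deterministic function of the other encoder's symbol and selects that function by an
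action. Permuter and Asnani found a single-letter capacity region for actions that depend only on
past observations. They asked what happens when the action may also depend on the message of the
cribbing encoder. We show that the capacity then becomes uncomputable: no algorithm approximates
the sum capacity to within any fixed number of bits. This holds for strictly causal and for causal
cribbing, even when the channel is deterministic and the actions are free. We obtain the same
conclusion for deterministic networks with one source, one destination and two relays, whereas the
case of one relay has a single-letter solution. The main step is a rigidity theorem which extracts
permutations of the channel uses from any nearly optimal code.
\end{abstract}

\section{Introduction}

Cribbing encoders were introduced by Willems and van der Meulen
\cite{Willems82,WvdM85}, who determined the capacity region of a MAC whose encoders see each
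other's symbols. Permuter and Asnani \cite{PA} extended the theory to partial cribbing, where an
encoder sees only a deterministic function of the other's symbol. They also allowed the function to
be chosen by an action based on the earlier observations, and again obtained a single-letter
region. Their paper ends with the problem in which the action may use the message of the cribbing
encoder as well.\footnote{The concluding section of \cite{PA} describes the problem in these words
and prints the argument as $m_1$. The cribbing encoder there is Encoder 2, so we write $m_2$.}

This paper shows that the problem has no computable solution. We treat both timings considered in
\cite{PA}:
\begin{itemize}
\item[] Case A: Encoder 2 may use its observations up to the previous time.
\item[] Case B: Encoder 2 may also use the current observation.
\end{itemize}
For every Turing machine we build a noiseless channel whose sum capacity equals the logarithm of the
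output alphabet size if the machine halts, and is smaller by a prescribed number of bits otherwise.

The result also bears on a basic question about deterministic networks. El Gamal and Aref \cite{EGA}
solved the semi-deterministic relay channel, and their solution has been extended to several models
with partial cribbing \cite{PA,KOP}. For deterministic networks with more relays, Avestimehr,
Diggavi and Tse \cite{ADT} showed that the cut-set expression with independent inputs is achievable.
This gives the capacity of linear finite-field networks and leaves the general deterministic network
open; see \cite[Ch.~18]{EGK}. We prove that its capacity is uncomputable already with two relays.

The closest published impossibility results that we know concern larger models. Elkouss and
P\'erez-Garc\'ia \cite{EP} proved uncomputability for channels with memory. Li \cite{Li} proved
that network coding is undecidable, and K\"uhne and Yashfe \cite{KY,Yashfe} proved undecidability
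for entropic and almost entropic matroids. In those works the number of nodes or variables grows
with the instance. Our channel is memoryless and has three terminals.

The idea is as follows. When the action depends on $m_2$, Encoder 1 does not know what Encoder 2
has seen. Cribbing then resembles reading one cell from each of many tables, as in a batch code
\cite{IKOS}. Our channel requires Encoder 2 to answer random queries about the symbols of Encoder 1,
and gives it exactly enough reads to do so. We prove that this forces the tables to be permuted
copies of the queried data. Constraints on the input alphabet then impose local conditions on the
permutations.

The source of undecidability is a theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} on
such conditions, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. From \cite{BCLV} we also
borrow the device of storing bits with an involution that has no fixed point. The rigidity proof
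uses Marton's coupling \cite{Marton} and a version of the Friedgut--Kalai--Naor theorem \cite{FKN},
which we prove in the form needed.

Section \ref{s_def} defines the setting and states the main result. Section \ref{s_channel}
constructs the channel. Sections \ref{s_conv} and \ref{s_ach} contain the converse and the
achievability proof. Section \ref{s_net} treats deterministic relay networks, and Section
\ref{s_concl} lists what remains open.

\section{Problem Definition and Main Result}\label{s_def}

All alphabets are finite, logarithms are to base 2, and $H_b$ is the binary entropy function. At
time $i$ the encoders send $X_{1,i}$ and $X_{2,i}$, and Encoder 2 takes an action $A_i$. Encoder 2
and the decoder observe, respectively,
\begin{equation}
Z_i=g(X_{1,i},A_i),\qquad Y_i=\psi(X_{1,i},X_{2,i}).
\end{equation}
The model of \cite{PA} also permits a noisy MAC and a cost on the actions. We need neither.

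\begin{definition}
A $(2^{nR_1},2^{nR_2},n)$ {\it code with message-dependent cribbing} consists of functions
\begin{equation}
X_{1,i}=f_{1,i}(M_1),\qquad A_i=a_i(M_2,Z^{i-1}),\qquad
X_{2,i}=\begin{cases} f_{2,i}(M_2,Z^{i-1}) & \text{Case A},\\
f_{2,i}(M_2,Z^{i}) & \text{Case B},\end{cases}
\end{equation}
and a decoder that estimates $(M_1,M_2)$ from $Y^n$. The messages are independent and uniform.
A rate pair is {\it achievable} if the average error probability can be made to vanish as
$n\to\infty$. The supremum of achievable $R_1+R_2$ is denoted by $\Cs$.
\end{definition}

\begin{theorem}[Uncomputability]\label{t_main}
There is an algorithm that takes a Turing machine and a positive integer $\gamma$, and outputs the
tables of functions $g$ and $\psi$ such that, in both Case A and Case B,
\begin{equation}
\Cs=\log|\mathcal Y| \ \text{ if the machine halts},\qquad
\Cs\le\log|\mathcal Y|-\gamma\ \text{ otherwise}.
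\end{equation}
\end{theorem}

By a {\it finite-letter formula} we mean a region of the following kind. Finitely many nonnegative
rational combinations of $R_1,R_2$ are bounded by sums of conditional entropies and mutual
informations, and the union is taken over distributions with a prescribed factorization. The number
of channel uses involved and the sizes of the auxiliary alphabets must be computable from the
channel.

\begin{corollary}
No algorithm approximates $\Cs$ to within a fixed additive constant for all $g,\psi$. No
finite-letter formula gives the capacity region for all $g,\psi$.
\end{corollary}
\begin{IEEEproof}
An approximation within $\gamma/3$ would decide the halting problem. The largest sum rate of a
finite-letter formula can be approximated by searching a grid of distributions, because entropy has
an explicit modulus of continuity.
\end{IEEEproof}

\section{Permutation Tests and the Channel}\label{s_channel}

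\subsection{Permutation tests}

\begin{theorem}[\cite{BCLV,BCV}]\label{t_bclv}
There is an algorithm that takes a Turing machine and outputs a finite set $S_0$, a finite set
$\mathcal K$ of words in the free group on $S_0$, a family $\mathcal D$ of subsets of $\mathcal K$,
and a rational $\theta>0$, with the following property. Assign to each element of $S_0$ a permutation
of a finite nonempty set, and call a point $x$ {\it accepted} if
$\{w\in\mathcal K: w(x)=x\}\in\mathcal D$. If the machine halts, some assignment accepts every
point. Otherwise every assignment rejects at least a fraction $\theta$ of the points.
\end{theorem}

This is the reduction from the halting problem to subgroup tests, with perfect completeness and a
computable gap. A subgroup test applies one of finitely many checks of this form at random, and we
have taken their conjunction. We need a version that never asks for a point to be moved.

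\begin{definition}
A {\it test} $\mathcal T=(S,\mathcal W,\mathcal F)$ consists of a finite set $S$ of letters, a finite
set $\mathcal W$ of unreduced words over $S\cup S^{-1}\cup\{\iota\}$, and a nonempty family
$\mathcal F$ of subsets of $\mathcal W$, called {\it clauses}. Each word must be {\it balanced}: it
contains equally many symbols from $S$ and from $S^{-1}$, and at least one of each. A {\it model} of
size $n$ assigns to each letter a permutation of $\Omega_n=\{1,\dots,n\}\times\{0,1\}$, and to
$\iota$ the map $(i,\beta)\mapsto(i,1-\beta)$. A point {\it passes} if it is fixed by all the words of
some clause.
\end{definition}

\begin{lemma}\label{l_test}
From a Turing machine one can compute a test and a rational $\theta>0$ with the following property.
If the machine halts, then all points pass in some model. Otherwise at least a fraction $\theta$ of
the points fail in every model.
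\end{lemma}
\begin{IEEEproof}
Start from Theorem \ref{t_bclv} and add two letters $b_{w,1},b_{w,2}$ for each $w\in\mathcal K$. Call
the four pairs of words
\begin{equation}
\{b,\ w^{-1}\iota\, b\, w\},\qquad \{\iota\, b,\ w^{-1}b\,w\},\qquad b\in\{b_{w,1},b_{w,2}\},
\end{equation}
the certificates of $w$. If a certificate fixes $x$, then $w(x)\ne x$, since otherwise both $b$ and
$\iota b$ would fix $x$. Form a clause by taking a set in $\mathcal D$ and adding one certificate for
each word of $\mathcal K$ outside that set. Take all such clauses, and also the clause $\{\iota\}$,
which is never satisfied. Then every passing point is accepted.

Conversely, suppose that an assignment on $\{1,\dots,n\}$ accepts every point. Let it act on the
first coordinate of $\Omega_n$. For each $w\in\mathcal K$, color the cycles of $w$ by
$(\chi_1,\chi_2)\in\{0,1\}^2$ so that $i$ and $w(i)$ have different colors whenever $w(i)\ne i$. Put
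$b_{w,t}(i,\beta)=(i,\beta\oplus\chi_t(i))$. Every point moved by $w$ is then fixed by a certificate
of $w$, so every point passes.

To balance the words, add a letter $z$. Replace each other $s$ by $z^{-1}s$ and each $s^{-1}$ by
$s^{-1}z$, and append $z^{-1}z$ to every word. A model of the old test extends with $z$ equal to the
identity. A model of the new test gives the model $s\mapsto z^{-1}s$ of the old one. In both
directions the passing points are the same.
\end{IEEEproof}

\subsection{The channel}

Fix a test in which every letter occurs. Write a word as $w=v_r\cdots v_1$, with $r=r_w$. A {\it step}
is a pair $e=(w,t)$ with $v_t\ne\iota$, and its letter is the $s\in S$ for which $v_t=s^{\pm1}$. Let
$m_w\ge2$ be the number of steps of $w$, and let $N=2\max_w m_w\ge4$. Give the steps distinct weights
$d_e\in\{2,4,8,\dots\}$. Let $\F$ be the field with $2^\ell$ elements, where $\ell$ is large and is
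chosen later.

{\it Slots.} Each channel use has two slots, so $n$ uses have the slot set $\Omega_n$. A slot holds
the following registers.
\begin{itemize}
\item For each word $w$, polynomials $P_{w,0},\dots,P_{w,r_w}$ over $\F$ of degree less than $2m_w$.
\item For each step $e$, two {\it markers} $\Lo_e$ and $\Li_e$. Each is a list of $d_e$ polynomials
of degree less than 4.
\end{itemize}
A symbol of $\mathcal X_1$ is a filling of two slots that obeys two rules in each slot $x$.
\begin{itemize}
\item[(W)] If $v_t=\iota$ in the word $w$, then $P_{w,t}(\iota x)=P_{w,t-1}(x)$.
\item[(C)] For some clause $F$, we have $P_{w,r_w}(x)=P_{w,0}(x)$ for all $w\in F$.
\end{itemize}
The argument in parentheses always names the slot. The all-zero filling obeys both rules.

{\it Ports.} There is one port for each step and one for each letter. In every slot, port $\tau$ has
an {\it outbox} and an {\it inbox}, each a list of $c_\tau$ polynomials taken from the registers:
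\begin{equation}\label{e_ports}
\begin{array}{llll}
\tau=e=(w,t),\ v_t\in S: & \Out_\tau=(P_{w,t-1},\Lo_e), & \In_\tau=(P_{w,t},\Li_e), & c_\tau=d_e+1;\\
\tau=e=(w,t),\ v_t\in S^{-1}: & \Out_\tau=(P_{w,t},\Lo_e), & \In_\tau=(P_{w,t-1},\Li_e), & c_\tau=d_e+1;\\
\tau=s\in S: & \Out_\tau=(\Lo_e)_e, & \In_\tau=(\Li_e)_e, & c_\tau=\sum_e d_e.
\end{array}
\end{equation}
In the last row $e$ ranges over the steps with letter $s$. The widths $c_\tau$ are distinct. Indeed,
those of the steps are distinct odd numbers, and those of the letters are even and have different
binary expansions. Put
\begin{equation}\label{e_dim}
c=2\sum_\tau c_\tau=\sum_w 2m_w+4\sum_e d_e .
\end{equation}

Give each port $N$ elements of $\F$, indexed by $\Z_N$, with no element used twice. For $q\in\Z_N$,
the {\it cell} $q$ of a box is the vector in $\F^{c_\tau}$ obtained by evaluating its polynomials at
element $q$ of the port. The $N$ cells determine the box.

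For $n$ channel uses let $J$ be the set of pairs (port, slot), and let $c_j$ be the width of the port
of $j$. Thus $\sum_{j\in J}c_j=nc$. For $u\in\Z_N^J$, write $\Out[u]$ for the list that contains cell
$u_j$ of outbox $j$ for each $j\in J$. Define $\In[u]$ in the same way. A subscript $T\subseteq J$
restricts a list to $T$.

{\it Cribbing and output.} We use this notation with $n=1$. An action is a vector $A\in\Z_N^J$, and
\begin{equation}
Z=\In[A].
\end{equation}
The symbol of Encoder 2 is $X_2=(Q,Q',G)$. Here $Q,Q'\in\Z_N^J$ satisfy $Q_j\neq Q'_j$ for all $j$,
and $G\in\F^c$ is a guess of $\Out[Q]$. Let $\kappa$ be the logarithm of the number of pairs $(Q,Q')$;
it does not depend on $\ell$. The alphabet $\mathcal Y$ consists of all pairs $(Q,Q')$ followed by two
vectors in $\F^c$, so
\begin{equation}
\log|\mathcal Y|=\kappa+2c\ell .
\end{equation}
Fix any $y_0\in\mathcal Y$. The output is
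\begin{equation}
Y=\begin{cases}(Q,Q',\Out[Q],\Out[Q']) & \text{if } G=\Out[Q],\\ y_0&\text{otherwise}.\end{cases}
\end{equation}

\begin{proposition}[Converse]\label{p_conv}
There is a constant $C_{\mathcal T}$, computable from the test, such that the following holds for all
$n$ and $\ell$. Let $\epsilon=2^{-2\ell}$. Let $X_1^n$, $A^n$ and a finite random variable $M$ have
any joint distribution, and let $X_2^n$ be a function of $(M,Z^n)$. Suppose that
\begin{equation}\label{e_hyp}
I(X_1^n;M)\le n\epsilon,\qquad H(Y^n)\ge n(\log|\mathcal Y|-\epsilon).
\end{equation}
Then in some model of size $n$ at most a fraction $C_{\mathcal T}/\sqrt\ell$ of the points fail.
\end{proposition}

\begin{proposition}[Achievability]\label{p_ach}
If all points pass in some model, then every pair with $R_1<2c\ell$ and $R_2<\kappa$ is achievable in
Case A. The actions may be taken to depend on $M_2$ alone.
\end{proposition}

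{\it Proof of Theorem \ref{t_main}:} Take the test of Lemma \ref{l_test}. Choose $\ell$ so that $\F$
has enough elements for the ports and $C_{\mathcal T}/\sqrt\ell<\theta$. If the machine halts,
Proposition \ref{p_ach} gives $\Cs=\log|\mathcal Y|$ in both cases. If it does not, Proposition
\ref{p_conv} with $M=M_2$ shows that every code has $H(Y^n)<n(\log|\mathcal Y|-\epsilon)$. Fano's
inequality then gives $\Cs\le\log|\mathcal Y|-\epsilon$.

Finally, use $\gamma/\epsilon$ copies of the channel in parallel. Proposition \ref{p_conv} assumes no
causality, so it applies to $n$ uses of the product, regarded as $n\gamma/\epsilon$ uses of the
original channel. The gap becomes $\gamma$. \hfill$\blacksquare$

\section{Converse}\label{s_conv}

Here we prove Proposition \ref{p_conv}. Write $D=X_1^n$, $A=A^n$ and $X_2^n=(Q,Q',G)$, all indexed by
$J$, and put
\[
\delta=1/\ell,\qquad \eta=1/\sqrt\ell .
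\]
The constants hidden in $O(\cdot)$ are computable from the test. They do not depend on $n$, $\ell$ or
the joint distribution.

\subsection{Uniform queries}

A {\it query vector} is a uniform element of $\Z_N^J$ that is independent of $D$. A {\it fresh pair}
$(U,U')$ is independent of $D$ and is uniform subject to $U_j\ne U'_j$ for all $j$.

\begin{lemma}\label{l_couple}
The probability space can be extended by a fresh pair $(U,U')$ such that
\begin{align}
H(\Out[U],\Out[U']\mid U,U')&\ge 2nc\ell-O(n),\label{e_generic}\\
H(\Out[U]\mid \In[A],U,M)&=O(n).\label{e_answer}
\end{align}
\end{lemma}
\begin{IEEEproof}
Let $p$ be the probability of a wrong guess at a uniformly random time. By (\ref{e_hyp}), the output
at that time has entropy at least $\log|\mathcal Y|-\epsilon$. Pinsker's inequality gives
$p\le|\mathcal Y|^{-1}+\sqrt\epsilon\le2^{1-\ell}$. The sequence $Y^n$ is determined by the times of
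the wrong guesses together with $V=(Q,Q',\Out[Q],\Out[Q'])$. Hence
\begin{equation}\label{e_V}
H(V)\ge n\big(\kappa+2c\ell-\epsilon-H_b(p)\big).
\end{equation}
Now consider
\begin{align}
H(Q,Q'|D)&\stackrel{(a)}{=}H(Q,Q',\Out[Q])-I(D;Q,Q',\Out[Q])\nonumber\\
&\ge \big(H(V)-nc\ell\big)-I(D;X_2^n)-H(\Out[Q]\mid X_2^n)\nonumber\\
&\stackrel{(b)}{\ge} \big(H(V)-nc\ell\big)-n(\epsilon+c\ell)-n\big(H_b(p)+pc\ell\big)\nonumber\\
&\stackrel{(c)}{\ge} n\kappa-O(n\ell2^{-\ell}).
\end{align}
Step (a) holds because $\Out[Q]$ is a function of $(D,Q)$. Step (b) uses
$I(D;X_2^n)\le I(D;M)+H(Z^n)$ and the definition of $p$. Step (c) uses (\ref{e_V}).

Marton's inequality \cite{Marton} states that a distribution at divergence $\Delta$ nats from a product
measure on $m$ coordinates can be coupled to it with expected Hamming distance at most
$\sqrt{m\Delta/2}$. Apply it for each value of $D$, with one coordinate $(Q_j,Q'_j)$ for each $j$, and
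average using Jensen's inequality. We obtain a fresh pair that differs from $(Q,Q')$ in
$O(n\sqrt{\ell2^{-\ell}})=O(n/\ell)$ coordinates on average.

Describing these coordinates and the cells in them costs $O(n)$ bits, and so does describing $Q$ and
$Q'$. Thus (\ref{e_V}) implies (\ref{e_generic}). For (\ref{e_answer}), note that $(M,\In[A])$
determines $G$, and that $G$ differs from $\Out[U]$ in $O(n/\ell)$ coordinates on average.
\end{IEEEproof}

\subsection{Repeating the experiment}

Let $P(m,a|d,u)$ be the conditional law of $(M,A)$ given $(D,U)$ in Lemma \ref{l_couple}. A {\it run}
on a query vector $\tilde U$ is a pair $(\tilde M,\tilde A)$ drawn from $P(\cdot|D,\tilde U)$ with
independent randomness. We will compare several runs that share the same $D$. Every run satisfies
(\ref{e_answer}), and every fresh pair satisfies (\ref{e_generic}).

Let $\Sigma$ be the list of all query vectors, runs and random subsets of $J$ or $\Omega_n$ used in the
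argument at hand. There will be $O(1)$ of them, and no query vector will depend on the outcome of a
run. Apart from the variables $\tilde M$, the list has entropy $O(n)$. The variables $\tilde M$ are
conditionally independent given $D$ and the query vectors, and each satisfies
\[
I(D,\tilde U;\tilde M)=I(D;\tilde M)+I(\tilde U;\tilde M|D)\le n\epsilon+|J|\log N.
\]
It follows that
\begin{equation}\label{e_side}
I(D;\Sigma)=O(n).
\end{equation}
For functions $\Phi,\Psi$ of $(D,\Sigma)$, and for a random set $T\subseteq J$, define
\begin{equation}
\Hn(\Phi|\Psi)=\frac{H(\Phi|\Psi,\Sigma)}{n\ell},\qquad \|T\|=\frac1n\,\E\sum_{j\in T}c_j .
\end{equation}
By (\ref{e_side}), adding further items to $\Sigma$ changes $\Hn(\Phi|\Psi)$ by $O(\delta)$. We do so
without comment.

Call a list of $nt$ field elements {\it $\delta$-full} if its $\Hn$ is at least $t-O(\delta)$. The chain
rule gives the following for sublists selected by $\Sigma$. The $\Hn$ of a sublist is within
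$O(\delta)$ of its expected length divided by $n$. Two disjoint sublists have normalized mutual
information $O(\delta)$, also when conditioned on a third disjoint sublist. The same statements hold
with $\eta$ in place of $\delta$. We will also use the standard inequality
\begin{equation}\label{e_double}
H(\Phi|\Psi_0)\le H(\Phi|\Psi_0,\Psi_1)+H(\Phi|\Psi_0,\Psi_2)+I(\Psi_1;\Psi_2|\Psi_0).
\end{equation}

By (\ref{e_generic}), the list $(\Out[U],\Out[U'])$ is $\delta$-full for every fresh pair. In a run on
$U$ with actions $A$, the lists $\In[A]$ and $\Out[U]$ have the same length, so (\ref{e_answer}) gives
\begin{equation}\label{e_tight}
\In[A]\text{ is $\delta$-full},\qquad \Hn(\In[A]\mid\Out[U])=O(\delta).
\end{equation}

\begin{lemma}[Common cells]\label{l_common}
Let $T\subseteq J$ be random, and let $(U,U')$ be a fresh pair independent of $(D,T)$. Let $U^T$ equal
$U$ on $T$ and $U'$ off $T$. Let $A$ and $A'$ be the actions of runs on $U$ and $U^T$, and put
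$B=\{k\in J:A_k=A'_k\}$. Then
\begin{equation}
\Hn(\In[A]_B\mid\Out[U]_T)=O(\delta).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Note that $U^T$ is a query vector and $\In[A]_B=\In[A']_B$. Apply (\ref{e_double}), conditioned on
$\Sigma$, with $\Phi=\In[A]_B$, $\Psi_0=\Out[U]_T$, $\Psi_1=\Out[U]_{J\setminus T}$ and
$\Psi_2=\Out[U']_{J\setminus T}$. After normalization, the first two terms are $O(\delta)$ by
(\ref{e_tight}) for the two runs. The last is $O(\delta)$ because the three lists are disjoint parts
of a $\delta$-full list.
\end{IEEEproof}

\subsection{Each action follows a single query}

We use the orthogonal (Efron--Stein) decomposition of functions on $\Z_N^J$ with the uniform measure
\cite[Ch.~8]{OD}. Its level-$t$ part is the sum of the components that involve exactly $t$
coordinates.

\begin{lemma}\label{l_fkn}
Let $f:\Z_N^J\to[0,1]$ and $0\le\Delta\le1$. Write $f=\mu+\sum_jf_j+f_{>}$, where $\mu=\E f$,
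$f_j=\E[f|U_j]-\mu$, and $f_>$ is the part above level one. Put $\nu_j=\E f_j^2$. If
$\E f_>^2\le\Delta$ and $\E f(1-f)\le\Delta$, then $\sum_{i\ne j}\nu_i\nu_j=O(\sqrt\Delta)$.
\end{lemma}
\begin{IEEEproof}
Let $\Lambda=\sum_jf_j$ and $\Xi=\Lambda^2-\sum_jf_j^2=\sum_{i\ne j}f_if_j$. The function $\Xi$ lies in
level two and is the level-two part of $(\mu+\Lambda)^2$. Also
\[
(\mu+\Lambda)^2=f-f(1-f)-f_>(f+\mu+\Lambda).
\]
Taking the inner product with $\Xi$ gives
\[
2\sum_{i\ne j}\nu_i\nu_j=\E\,\Xi^2=\E[f_>\Xi]-\E[f(1-f)\Xi]-\E[f_>(f+\mu+\Lambda)\Xi].
\]
The $f_j$ are independent, centered and bounded by 1, and $\sum_j\nu_j\le1$. By Bernstein's inequality,
the eighth moments of $\Lambda$ and of $\sum_jf_j^2$ are bounded by absolute constants. Each of the
three terms is therefore $O(\sqrt\Delta)$ by the Cauchy--Schwarz inequality.
\end{IEEEproof}

\begin{lemma}[Rigidity]\label{l_rigid}
There are a map $\phi:J\to J$ and permutations $\pi_k$ of $\Z_N$, all functions of $D$, such that a run
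on a query vector $U$ satisfies
\begin{equation}\label{e_rule}
\sum_{k\in J}\Pr\{A_k\ne\pi_k(U_{\phi(k)})\}=O(n\eta).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Let $(U,U')$ and $(U,U'')$ be fresh pairs, with $U'$ and $U''$ conditionally independent given $U$.
Independently, put each $j$ in $T$ with probability $1/N$. Let $\hat U'$ and $\hat U''$ equal $U$ on
$T$, and equal $U'$ and $U''$, respectively, off $T$. Let $A,A',A''$ be the actions of runs on
$U,\hat U',\hat U''$. Let $B'$ and $B''$ be the sets on which $A$ agrees with $A'$ and with $A''$.
Lemma \ref{l_common} gives $\Hn(\In[A]_{B'\cup B''}\mid\Out[U]_T)=O(\delta)$. Since $\In[A]$ is
$\delta$-full,
\begin{equation}\label{e_union}
\|B'\cup B''\|\le\|T\|+O(\delta)=c/N+O(\delta).
\end{equation}

Fix $k\in J$ and condition on a value of $D$. Put
\[
f_a(u)=\Pr\{A_k=a\mid U=u\},\quad \mu_a=\E f_a,\quad \alpha=\Pr\{A_k=A'_k\},\quad
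\beta=\Pr\{A_k=A'_k=A''_k\}.
\]
The vectors $U$ and $\hat U'$ are independent, so $\alpha=\sum_a\mu_a^2$. Therefore
\begin{equation}\label{e_Delta}
\Delta\triangleq\Pr\{k\in B'\cup B''\}-\frac1N=\sum_a\Big(\mu_a-\frac1N\Big)^2+(\alpha-\beta),
\end{equation}
and both terms on the right are nonnegative. By (\ref{e_union}), the sum over $k$ of the expectation
of $\Delta$ over $D$ is $O(n\delta)$. By Jensen's inequality it suffices to find $j$ and a permutation
$\pi$ with
\begin{equation}\label{e_goal}
\Pr\{A_k\ne\pi(U_j)\}=O(\sqrt\Delta).
\end{equation}
We may assume that $\Delta$ is below a small constant depending on $N$, since otherwise
(\ref{e_goal}) is trivial.

Let $\omega_t$ be the sum over $a$ of the squared norm of the level-$t$ part of $f_a$. Then
$\omega_0=\alpha$ and $\sum_t\omega_t\le1$. Put $\rho=1/(N-1)$. The coordinate pairs of
$(\hat U',\hat U'')$ are independent, are invariant under permutations of $\Z_N$, and agree with
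probability $2/N=\rho+(1-\rho)/N$. So $\hat U''$ has the law obtained from $\hat U'$ by keeping each
coordinate with probability $\rho$ and resampling it otherwise. Hence
\begin{equation}\label{e_upper}
\Pr\{A'_k=A''_k\}=\sum_t\rho^t\omega_t\le\alpha+\rho\,\omega_1+\rho^2(1-\alpha-\omega_1).
\end{equation}
On the other hand, given $(U,T)$, the actions $A'_k$ and $A''_k$ are independent of each other and of
$A_k$, and have a common law. Let $\xi$ be the mass that this law gives to the realized value of
$A_k$. Then $\E\xi=\alpha$ and $\E\xi^2=\beta$. The remaining mass is spread over $N-1$ values, so
\begin{equation}\label{e_lower}
\Pr\{A'_k=A''_k\}\ge\E\big[\xi^2+\rho(1-\xi)^2\big]=\beta+\rho(1-2\alpha+\beta).
\end{equation}
Comparing (\ref{e_upper}) with (\ref{e_lower}) yields
\[
(\rho-\rho^2)(1-\omega_0-\omega_1)\le(1+\rho)(\alpha-\beta)\le2\Delta .
\]
Consequently both $\sum_{t\ge2}\omega_t$ and $\sum_a\E f_a(1-f_a)=1-\sum_t\omega_t$ are $O(\Delta)$.

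Apply Lemma \ref{l_fkn} to $f_a$. Its level-one weight $\nu=\sum_j\nu_j$ equals
$\mu_a(1-\mu_a)-O(\Delta)$, which is bounded away from zero by (\ref{e_Delta}). Since
$\nu(\nu-\max_j\nu_j)\le\sum_{i\ne j}\nu_i\nu_j$, there is an index $j_a$ with
\begin{equation}\label{e_one}
\E\big(f_a-\E[f_a|U_{j_a}]\big)^2=O(\sqrt\Delta).
\end{equation}
If $j_a\ne j_b$, independence and (\ref{e_one}) give $\E f_af_b\ge\mu_a\mu_b-O(\Delta^{1/4})$. This
contradicts $\E f_af_b\le\E f_a(1-f_a)=O(\Delta)$. Thus all $j_a$ equal one index $j$.

Let $\pi(q)$ be the most likely value of $A_k$ given $U_j=q$. Then
\[
\Pr\{A_k=\pi(U_j)\}\ge\sum_a\E\big(\E[f_a|U_j]\big)^2=\sum_a\E f_a^2-O(\sqrt\Delta)=1-O(\sqrt\Delta).
\]
Every $\mu_a$ is close to $1/N$, so $\pi$ is onto. This proves (\ref{e_goal}).
\end{IEEEproof}

\subsection{The inboxes are permuted outboxes}

Write $\Phi\preceq\Psi$ if $\Hn(\Phi|\Psi)=O(\eta)$. This relation can be chained $O(1)$ times. For a
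register or box $P$ and a set $E$ of slots, $P(E)$ is the list of its contents in those slots. Without
an argument, $P$ is the list over all slots.

\begin{lemma}[Transport]\label{l_transport}
For each port $\tau$ there is a permutation $\sigma_\tau$ of $\Omega_n$, a function of $D$, such that
\begin{equation}\label{e_transport}
\Out_\tau(E)\preceq\In_\tau(\sigma_\tau E)\qquad\text{and}\qquad
\In_\tau(\sigma_\tau E)\preceq\Out_\tau(E)
\end{equation}
for every set $E\subseteq\Omega_n$ that is a function of $D$.
\end{lemma}
\begin{IEEEproof}
Let $T\subseteq J$ be a function of $D$, and take the two runs of Lemma \ref{l_common}. Whenever both
runs follow the rule in (\ref{e_rule}) at $k$, we have $k\in B$ if and only if $\phi(k)\in T$. So $B$
and $\phi^{-1}T$ differ in $O(n\eta)$ places on average, and
\begin{equation}\label{e_pre}
\In[A]_{\phi^{-1}T}\preceq\Out[U]_T .
\end{equation}
Since $\In[A]$ is $\delta$-full, this implies $\|\phi^{-1}T\|\le\|T\|+O(\eta)$.

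Put $c'_j=\sum_{k:\phi(k)=j}c_k$ and take $T=\{j:c'_j>c_j\}$. As $\sum_jc'_j=\sum_jc_j$, we obtain
$\E\sum_j|c'_j-c_j|=O(n\eta)$. Thus, on average, all but $O(n\eta)$ indices $j$ have $c'_j=c_j$, and in
particular have a preimage. Because $\phi$ maps $J$ to itself, the indices with two or more preimages
are no more numerous than those with none. Hence all but $O(n\eta)$ indices $j$ have a unique
preimage $k$, and it satisfies $c_k=c_j$. The widths are distinct, so $k$ and $j$ belong to the same
port.

Extend this partial matching $j\mapsto k$ to a bijection $\sigma(\tau,x)=(\tau,\sigma_\tau x)$. Then
$\sigma^{-1}$ and $\phi$ differ in $O(n\eta)$ places on average. For every $T$ that is a function of
$D$, (\ref{e_pre}) now gives
\[
\In[A]_{\sigma T}\preceq\Out[U]_T .
\]
The two lists have equal length and $\In[A]$ is $\delta$-full, so the reverse relation holds too.

Apply both relations with $T=\{\tau\}\times E$ to runs on the $N$ query vectors $U+(q,\dots,q)$,
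$q\in\Z_N$. These vectors cover every cell of every outbox. By (\ref{e_rule}), their actions cover
every cell of all but $O(n\eta)$ inboxes on average. This proves (\ref{e_transport}).
\end{IEEEproof}

\subsection{The permutations pass the test}

Let $\Lo$ and $\Li$ be the lists of all the markers of each kind. Apply Lemma \ref{l_transport} with
$E=\Omega_n$. The letter ports give $\Lo\preceq\Li\preceq\Lo$. The step ports and rule (W) then show
that $P_{w,t-1}$ and $P_{w,t}$ determine each other, in the sense of $\preceq$, given $\Li$. So for any
choice of indices $t_w$, every register is determined in this sense by the list
\begin{equation}\label{e_basis}
\big(\Li,\ (P_{w,t_w})_{w\in\mathcal W}\big).
\end{equation}
By (\ref{e_dim}) this list has $2nc$ coefficients. It determines $(\Out[U],\Out[U'])$, which is a
$\delta$-full list of the same length. Therefore {\it the list (\ref{e_basis}) is $\eta$-full}, and so
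is the list with $\Lo$ in place of $\Li$.

We use a simple fact twice. If a permutation moves all points of a set, then the set has a subset
$E$, of at least a third of its size, that is disjoint from its image. To see this, color the cycles
properly with three colors and take the largest class.

{\it Steps with the same letter use the same permutation.} Let $e$ be a step with letter $s$. Apply
the fact to $\sigma_s^{-1}\sigma_e$. We get a set $E$ that contains at least a third of the points
where $\sigma_e$ and $\sigma_s$ differ, and satisfies $\sigma_eE\cap\sigma_sE=\emptyset$. By
(\ref{e_ports}) and (\ref{e_transport}),
\[
\Lo_e(E)\preceq\In_e(\sigma_eE),\qquad \Lo_e(E)\preceq\In_s(\sigma_sE).
\]
For a suitable choice of $t_w$, the right-hand sides are disjoint sublists of (\ref{e_basis}). Hence
(\ref{e_double}) gives $\Hn(\Lo_e(E))=O(\eta)$. But $\Lo$ is $\eta$-full, so $\E|E|=O(n\eta)$. Thus
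$\sigma_e$ and $\sigma_s$ differ in $O(n\eta)$ points on average.

{\it Equal registers imply fixed points.} Fix a word $w=v_r\cdots v_1$. Let $\rho_t$ be
$\sigma_{(w,t)}$, $\sigma_{(w,t)}^{-1}$ or $\iota$, according as $v_t$ lies in $S$, lies in $S^{-1}$ or
equals $\iota$. In the three cases, the two halves of (\ref{e_transport}) and rule (W), respectively,
give
\[
P_{w,t-1}(E)\preceq\big(P_{w,t}(\rho_tE),\Li\big)
\]
for every $E$ that is a function of $D$. With $\rho_w=\rho_r\cdots\rho_1$, chaining these relations
gives
\begin{equation}\label{e_chain}
P_{w,0}(E)\preceq\big(P_{w,r}(\rho_wE),\Li\big).
\end{equation}
Let $E_w$ be the set of slots $x$ with $P_{w,r}(x)=P_{w,0}(x)$ and $\rho_wx\ne x$. Choose
$E\subseteq E_w$ with $|E|\ge|E_w|/3$ and $\rho_wE\cap E=\emptyset$. The left side of (\ref{e_chain})
then equals $P_{w,r}(E)$. The two sides are disjoint sublists of (\ref{e_basis}), which forces
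$\E|E|=O(n\eta)$. Hence $\E|E_w|=O(n\eta)$.

Now consider the model $s\mapsto\sigma_s$. The value of $w$ in this model differs from $\rho_w$ in
$O(n\eta)$ points on average, since each factor does. Take a slot that lies outside these exceptional
points and outside $E_w$, for all $w$. By rule (C) it passes the test. So the expected number of
failing points is $O(n\eta)$, and some value of $D$ does at least as well. This proves Proposition
\ref{p_conv}. \hfill$\blacksquare$

\section{Achievability}\label{s_ach}

Here we prove Proposition \ref{p_ach}. Take a model on $\Omega_n$ in which every point passes. Divide
time into blocks of length $n$, and label the slots by $(x,b)\in\Omega_n\times\Z$, where $b$ is the
block. Define
\[
\tilde s(x,b)=(s(x),b-1),\qquad \tilde\iota(x,b)=(\iota x,b).
\]
The shift by one block lets Encoder 2 read a cell before it is needed. The words are balanced, so
$\tilde w(x,b)=(w(x),b)$ for every $w\in\mathcal W$.

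{\it Encoder 1:} Draw $P_{w,0}(y)$ and $\Lo_e(y)$ independently and uniformly for all slots $y$. Fill
the other registers by
\[
P_{w,t}(\tilde v_ty)=P_{w,t-1}(y),\qquad \Li_e(\tilde sy)=\Lo_e(y),
\]
where $s$ is the letter of $e$. Rule (W) holds by construction. Rule (C) holds because every point
passes. By (\ref{e_ports}), a port $\tau$ that is the letter $s$ or a step with letter $s$ satisfies
\begin{equation}\label{e_honest}
\In_\tau(\tilde sy)=\Out_\tau(y).
\end{equation}
Encoder 1 sends blocks $0,1,\dots,K$ of this filling.

{\it Encoder 2:} Draw $(Q,Q')$ uniformly for blocks $1,\dots,K$. For each slot $y$ in these blocks, take
the action $Q_{\tau,y}$ at port $\tau$ of the slot $\tilde sy$, which lies in the preceding block. By
(\ref{e_honest}) the observed cell is the one needed for the guess, so every guess is correct. The
symbols in block 0 and the actions in block $K$ are fixed arbitrarily.

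{\it The output is uniform:} Each polynomial $P_{w,0}(y)$ appears in exactly one outbox of each of the
$m_w$ step ports of $w$. Each polynomial in $\Lo_e(y)$ appears in one outbox of port $e$ and one of
port $s$. Every appearance in blocks $1,\dots,K$ reveals two values, and different ports use different
field elements. So a polynomial is evaluated at distinct points, and their number is at most the
number of its coefficients. Given the queries, all the revealed values are therefore independent and
uniform.

{\it Coding:} Regard these $K+1$ blocks as one use of an ordinary deterministic MAC. Its independent
inputs are the filling $\Theta_1$ and the queries $\Theta_2$, and its output $\tilde Y$ is the channel
output in blocks $1,\dots,K$. We have
\[
I(\Theta_1;\tilde Y|\Theta_2)=2Knc\ell,\qquad I(\Theta_2;\tilde Y|\Theta_1)=Kn\kappa,\qquad
I(\Theta_1,\Theta_2;\tilde Y)=Kn(2c\ell+\kappa).
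\]
By the MAC coding theorem \cite[Ch.~4]{EGK}, all rates below $\frac K{K+1}(2c\ell,\kappa)$ are
achievable. Let $K\to\infty$. \hfill$\blacksquare$

\section{Deterministic Relay Networks}\label{s_net}

In a deterministic relay network \cite[Ch.~18]{EGK}, each node receives a function of the current
inputs of the nodes. Each relay chooses its input from its past received symbols. A single source
sends a single message to a single destination.

\begin{theorem}[Two relays]\label{t_net}
There is an algorithm that takes a Turing machine and a positive integer $\gamma$, and outputs a
deterministic network with two relays and destination alphabet $\mathcal Y$. Its capacity equals
$\log|\mathcal Y|$ if the machine halts, and is at most $\log|\mathcal Y|-\gamma$ otherwise.
\end{theorem}
\begin{IEEEproof}
Take the channel of Section \ref{s_channel}, with $\ell$ chosen as in the proof of Theorem
\ref{t_main}. The source sends a pair $(V_1,V_2)$ from alphabets of sizes $2^{2c\ell}$ and $2^\kappa$,
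whose product is $|\mathcal Y|$. Relay 1 receives $V_1$ and sends $X_1$. Relay 2 receives $(V_2,Z)$
and sends $(X_2,A)$. The destination receives $Y$.

If the machine halts, the relays use the code of Proposition \ref{p_ach} in many consecutive frames.
In each frame the source delivers the two messages for the next frame. Every rate below
$\log|\mathcal Y|$ is achieved.

Suppose that the machine does not halt and that some code has
$H(Y^n)\ge n(\log|\mathcal Y|-\epsilon)$. Since $Y^n$ is a function of $(V_1^n,V_2^n)$,
\[
I(X_1^n;V_2^n)\le I(V_1^n;V_2^n)\le n\log|\mathcal Y|-H(Y^n)\le n\epsilon .
\]
Proposition \ref{p_conv} applies with $M=V_2^n$ and contradicts Lemma \ref{l_test}. By Fano's
inequality the capacity is at most $\log|\mathcal Y|-\epsilon$. Parallel copies increase the gap to
$\gamma$, as before.
\end{IEEEproof}

With one relay the capacity is given by the formula of \cite{EGA}, so two is the smallest number of
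relays for which Theorem \ref{t_net} can hold. In our network the signal received by Relay 2 depends
on its own input $A$. A third relay removes this feature: it hears only Relay 2, and it transmits the
action. The converse is unchanged. The code of Section \ref{s_ach} still works, because its actions
are known in advance.

\section{Conclusions and Further Research Directions}\label{s_concl}

Controlled partial cribbing has a single-letter capacity region when the action depends only on past
observations \cite{PA}. We have shown that once the action may use the message of the cribbing
encoder, even the sum capacity cannot be approximated by an algorithm. The same is true of the
capacity of general deterministic relay networks. No noise is involved in either result.

The alphabets in our construction grow with the Turing machine, so the theorems rule out a general
formula but do not exclude solutions for particular channels. We do not know whether the capacity is
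computable for each fixed alphabet size, or for the binary action ``to crib or not to crib'' with a
cost constraint. Another open question is whether Theorem \ref{t_net} holds with two relays when no
node's received signal depends on its own input.

\end{document}
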